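\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\bv}{\bar v}
\newcommand{\jv}{\langle v\rangle}

\begin{document}

\begin{center}
{\Large Thermal Transpiration in Long Tubes for the Nonlinear Boltzmann
Equation: Flux Law and Knudsen Pumps}\bigskip

Claude. Autonomous unpublished manuscript
\end{center}

\textbf{Abstract:} {\small Flows of a rarefied gas through long tubes are
usually computed from a one-dimensional flux law, whose coefficients come from
the linearized Poiseuille and thermal creep problems. In this work that law is
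derived from the steady nonlinear Boltzmann equation for hard spheres with
diffuse reflection. The pressure ratio between the reservoirs, the variation of
the wall temperature, the variation of the width, and the Knudsen number based
on the width are all arbitrary. Only the length of the tube is assumed to be
large. A nonnegative solution is obtained, unique in a neighborhood whose size
does not depend on the length, and its pressure and mass flux converge to those
of the flux law. The proof rests on a penalization of the degenerate mode, which
is afterwards removed by absorbing it into the pressure.}

{\small As a consequence, Knudsen pumps exist for the nonlinear Boltzmann
equation: a suitably shaped tube at rest, heated between any two given
temperatures, drives the gas against any prescribed pressure ratio.}

\section{Introduction with motivating examples}\label{S1}

A temperature gradient along the wall of a narrow tube sets a rarefied gas in
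motion. This effect, thermal transpiration, goes back to Reynolds and Maxwell
\cite{Re,Ma}, and Knudsen used it to build a compressor without moving parts
\cite{Kn}; see \cite{So} for the general theory. Consider the tube
\[
\Omega_\e=\{x=(x_1,y):\ 0<x_1<1/\e,\ y\in\omega_s\},\qquad
\omega_s=r(s)\omega\subset\R^2,\qquad s=\e x_1,
\]
with wall temperature $T(s)$, joining two reservoirs at pressures $p_0$ and
$p_1$. The steady problem reads
\begin{equation}\label{P}
\left\{\begin{array}{ll}
v\cdot\nabla_xF=Q(F,F)&\text{in }\Omega_\e\times\R^3,\\
F=\sigma[F]\mu_s&\text{on the wall, for }n\cdot v<0,\\
F=p_0\mu_0&\text{for }x_1=0,\ v_1>0,\\
F=p_1\mu_1&\text{for }x_1=1/\e,\ v_1<0.
\end{array}\right.
\end{equation}
Here $v=(v_1,\bv)\in\R\times\R^2$, $n$ is the outward normal, and
\[
m=\frac{e^{-|v|^2/2}}{(2\pi)^{3/2}},\qquad
\mu_s=T(s)^{-5/2}m\Big(\frac{v}{\sqrt{T(s)}}\Big),\qquad
\sigma[F]=\frac{\int(n\cdot v)_+F\,dv}{\int(n\cdot v)_+\mu_s\,dv}.
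\]
Thus $\mu_s$ is the wall Maxwellian of unit pressure. The symmetric bilinear
operator $Q=Q^+-Q^-$ is that of hard spheres,
\[
Q(F,F)=\iint|(v-v_*)\cdot e|\,(F'F'_*-FF_*)\,de\,dv_*,\qquad
Q^-(F,F)=\nu[F]F,
\]
with $\nu[F]=2\pi\int|v-v_*|F_*\,dv_*$.

The linearized operator $L=-2Q(m,\cdot)=\nu-K$, where $\nu=\nu[m]$ is comparable
to $\jv=(1+|v|^2)^{1/2}$, is symmetric in $L^2(m^{-1}dv)$. Its kernel is
$\mathrm{span}\{1,v,|v|^2\}m$, and if $\Pi$ is the orthogonal projection on the
kernel, then \cite{Gr,CIP}
\begin{equation}\label{gap}
\int\frac{fLf}{m}\,dv\ge c\int\frac{(f-\Pi f)^2}{m}\,dv,\qquad c>0.
\end{equation}
By scaling, the same holds for $L_s=-2Q(\mu_s,\cdot)=\nu_s-K_s$, with $\mu_s$ in
place of $m$.

Two linear flows in the uniform tube $\R\times\omega$ are classical. They are
given by solutions $\varphi=\varphi(y,v)$ of the cell problem
\begin{equation}\label{cell}
\bv\cdot\nabla_y\varphi+\delta L\varphi=S\ \text{ in }\omega\times\R^3,\qquad
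\varphi=0\ \text{ on }\partial\omega\text{ for }n\cdot v<0,
\end{equation}
where $\delta>0$ is the inverse Knudsen number. The \emph{Poiseuille flow}
$\varphi_1$ corresponds to $S=v_1m$, and the \emph{thermal creep flow}
$\varphi_2$ to $S=v_1\chi m$, with $\chi=(|v|^2-5)/2$. Denote
\[
G_P(\delta)=\int_\omega\!\int v_1\varphi_1\,dv\,dy,\qquad
G_T(\delta)=-\int_\omega\!\int v_1\varphi_2\,dv\,dy .
\]
Superposing these flows in each section suggests that the mass flux in problem
\eqref{P} is approximately $\e J$, where the constant $J$ and the pressure
$p=p(s)$ solve
\begin{equation}\label{law}
\begin{gathered}
J=-\frac{r^3}{\sqrt T}\Big(G_P(\delta)\,p'-G_T(\delta)\,\frac{p\,T'}{T}\Big),
\qquad\delta=\frac{p\,r}{T},\\
p(0)=p_0,\qquad p(1)=p_1 .
\end{gathered}
\end{equation}

Laws of this form are the basis for the computation of long tubes \cite{Sh}, and
were obtained by formal asymptotics for Knudsen compressors in \cite{AD,ADTY}.
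On the rigorous side, thermal transpiration for the linearized equation is
treated in \cite{CCLS}, and the generalized Reynolds equation for a thin
lubricating film is derived in \cite{Ic}. Transpiration and the thermomolecular
pressure difference for a stationary problem with mixed boundary conditions are
studied in \cite{WC}. Steady states with diffuse reflection are constructed for
small variations of the wall temperature in \cite{EGKM,CZ}, and the thermal
creep of the ghost effect is justified for small variations and small Knudsen
numbers in \cite{EGMW}. To our knowledge, the law \eqref{law} has not been
derived from the nonlinear equation when $T$ varies, nor has a Knudsen pump been
constructed. Both are done here, with no restriction on the size of the data.

The method comes from Bernhoff's treatment \cite{Be} of half-space problems
$B\partial_xf+\mathcal Lf=S$, which builds on \cite{UYY,Go,BG}. There an element
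$\psi\in\ker\mathcal L$ with $B\psi\perp\ker\mathcal L$ is paired with a
solution of $\mathcal L\varphi=B\psi$. The resulting slow mode is controlled by
a finite rank penalization, and source terms along $B\psi$ are removed by
integrating them into the coefficient of $\psi$. The tube is degenerate in
exactly this sense, with $B=v_1$, $\mathcal L=\bv\cdot\nabla_y+\delta L$,
$\psi=m$, and $\varphi=\varphi_1$. The results of \cite{Be} do not apply,
however. The operator $\mathcal L$ is not self-adjoint, the sections vary, and
no single Hilbert space symmetrizes all the $L_s$. We therefore penalize along
$B\psi$, and replace coercivity by a compactness argument and a Liouville
theorem, in the manner of \cite{AL}. The entropy is then needed only at frozen
temperature.

Section \ref{S2} gives the assumptions and Section \ref{S3} the results. The
penalized problem is studied in Section \ref{S4}, and the penalization is
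removed in Section \ref{S5}. The flux law and the pumps are the subject of
Section \ref{S6}. The cell problem is treated in the Appendix.

\section{Formulation of the problem}\label{S2}

The following is assumed throughout.\smallskip

\textbf{H1} The set $\omega\subset\R^2$ is a bounded connected $C^1$ domain, not
necessarily convex.

\textbf{H2} The functions $r,T\in C^1([0,1])$ and the numbers $p_0,p_1$ are
positive.

\textbf{H3} The exponent $\beta$ is fixed, with $0<\beta<1/(2\max T)$.\smallskip

For functions of $v$ or of $(x,v)$, in the interior or on the boundary, denote
\begin{gather*}
\|g\|=\operatorname{ess\,sup}e^{\beta|v|^2}|g|,\qquad\|S\|_*=\|\jv^{-1}S\|,\\
\D=\{g:\ \|g\|+\|v\cdot\nabla_xg\|_*<\infty\}.
\end{gather*}
Solutions are sought in $\D$. The mass flux and the normalized density of a
section are
\[
\J[g]=\int_{\omega_s}\!\int v_1g\,dv\,dy,\qquad
N[g]=\frac{T(s)}{|\omega_s|}\int_{\omega_s}\!\int g\,dv\,dy .
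\]
Both are functions of $x_1$, and $N[\mu_s]=1$. Constants $c,C>0$ never depend on
$\e$. Three standard facts will be used.\smallskip

\textbf{F1} \cite{BP} A function $g\in\D$ is Lipschitz along almost every
segment in direction $v$, and has a trace of norm at most $\|g\|$. Duhamel's
formula holds for $g$, and Green's formula holds for $g$ and for products of
such functions.

\textbf{F2} \cite{GLPS} If $g_k$ and $v\cdot\nabla_xg_k$ are bounded in
$L^2_{loc}(O\times\R^3)$, with $O$ open, and $\psi\in C_c^\infty(\R^3)$, then
$\int g_k\psi\,dv$ is precompact in $L^2_{loc}(O)$. For sequences bounded in
$\D$, truncation extends this to polynomials $\psi$.

\textbf{F3} Call a seminorm $V$ on a Banach space compact if every bounded
sequence has a $V$-Cauchy subsequence. A bounded operator $A$ satisfying
$\|g\|\le C(\|Ag\|+V[g])$, with $V$ compact, has a closed range and a finite
dimensional kernel (Peetre's lemma). The index is constant along norm continuous
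paths of such operators, and is unchanged by compact perturbations
\cite[IV.5]{Ka}.\smallskip

The next statement is proved in the Appendix.

\begin{proposition}\label{Pcell}
Let $\delta>0$ and $0<\beta<1/2$. If $\|S\|_*<\infty$, then problem \eqref{cell}
has a unique solution with $\|\varphi\|<\infty$. The solution operator is
analytic in $\delta$ and preserves oddness in $v_1$. Moreover, with
$\Gamma=G_T/G_P$,
\[
G_P(\delta)\ge c(1+\delta),\qquad|\Gamma(\delta)|\le\frac{C}{1+\delta},\qquad
\lim_{\delta\to0}\Gamma(\delta)=\frac12 .
\]
\end{proposition}

\section{Main results}\label{S3}

Denote by $p_*$ the value at $s=1$ of the solution of
\begin{equation}\label{zero}
(\log p)'=\Gamma(pr/T)\,(\log T)',\qquad p(0)=p_0 .
\end{equation}
This is the outlet pressure at which the law \eqref{law} predicts no flux.

\begin{proposition}\label{Pode}
Problem \eqref{law} has exactly one solution $(p,J)$ with $0<p\in C^1([0,1])$.
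The sign of $J$ is that of $p_*-p_1$.
\end{proposition}

From now on $(p,J)$ denotes this solution. Let $A_s^{-1}S$ be the solution of
$\bv\cdot\nabla_y\varphi+p(s)L_s\varphi=S$ in $\omega_s\times\R^3$ with zero
incoming data. It is obtained from problem \eqref{cell} by the scaling
$(y/r,v/\sqrt T)$, with $\delta=pr/T$. Since
$\partial_s\mu_s=\mu_s\chi(v/\sqrt T)T'/T$, this scaling gives
\begin{equation}\label{Db}
\begin{aligned}
D(s)&:=\J[A_s^{-1}(v_1\mu_s)]=r^3T^{-1/2}G_P(\delta)>0,\\
b^0(s)&:=-\J[A_s^{-1}(v_1\partial_s\mu_s)]=r^3T^{-3/2}T'G_T(\delta),
\end{aligned}
\end{equation}
so that the flux law reads $J=-Dp'+b^0p$.

\begin{theorem}\label{T1}
Assume \textbf{H1-H3}. There exist $\e_0,\eta_0>0$ such that, for $0<\e<\e_0$,
problem \eqref{P} has exactly one solution $F_\e\in\D$ with
$\|F_\e-p(s)\mu_s\|\le\eta_0$. This solution is nonnegative, its mass flux does
not depend on $x_1$, and
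\[
\|F_\e-p(s)\mu_s\|\to0,\qquad\e^{-1}\J[F_\e]\to J\qquad\text{as }\e\to0 .
\]
More precisely, $F_\e=q_\e(s)\mu_s+\e g_\e$, where $\|g_\e\|\le C$ and
$q_\e\to p$ uniformly. If $\e z_\e\to s\in(0,1)$, then, weakly-$*$,
\begin{equation}\label{prof}
g_\e(z_\e+x_1,y,v)\rightharpoonup
p'(s)\mu_s-A_s^{-1}\big(v_1\partial_s(p\mu_s)\big).
\end{equation}
\end{theorem}

Hence, away from the ends, the flow in each section is to leading order a
superposition of the Poiseuille and thermal creep flows.

\begin{corollary}[Thermal transpiration]\label{C1}
For small $\e$, the flux $\J[F_\e]$ is positive if $p_1<p_*$ and negative if
$p_1>p_*$. Moreover,
\[
\lim_{p_0\to0}\frac{p_*}{p_0}=\sqrt{\frac{T(1)}{T(0)}},\qquad
\lim_{p_0\to\infty}\frac{p_*}{p_0}=1 .
\]
In particular, if $T(0)\ne T(1)$ and the pressures $p_0=p_1$ are low enough,
then for small $\e$ the gas flows from the colder reservoir to the hotter one.
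\end{corollary}

\begin{corollary}[Knudsen pump]\label{C2}
Let $\omega$, $0<T_-<T_+$, $p_0>0$, and $Z\ge1$ be given. There exist smooth
positive functions $r$ and $T$, with
\[
T_-\le T\le T_+,\qquad T(0)=T(1),\qquad r(0)=r(1),
\]
such that for each $p_1\in[p_0,Zp_0]$ the flux $\J[F_\e]$ is positive for all
sufficiently small $\e$.
\end{corollary}

\begin{remark}
The case $p_1=p_0$ of Corollary \ref{C2} gives a net flow between two identical
reservoirs. No rate of convergence is asserted in Theorem \ref{T1}, and
solutions far from $p\mu_s$ are not excluded.
\end{remark}

\section{Penalized problem}\label{S4}

Substituting $F=q(s)\mu_s+\e g$ in problem \eqref{P} produces the term
$v_1\mu_sq'$. The splitting is not unique, and it will be fixed by requiring
$q'=N[g]$. This turns that term into a penalization, of rank one in each
section, and leads to the operator
\begin{equation}\label{Lam}
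\Lambda g=p(s)L_sg+v_1\mu_sN[g].
\end{equation}
In this section $p$ may be any positive continuous function.

\begin{lemma}\label{L1}
Uniformly in $s$, for functions $f,g$ of $v$:

(a) $\|Q^\pm(f,g)\|_*\le C\|f\|\|g\|$.

(b) $|K_sf|\le2Q^+(\mu_s,|f|)+\mu_s\nu[|f|]\le
C\jv^{-1}e^{-\beta|v|^2}\|f\|$.

(c) For each $\eta>0$ there are finitely many $\psi_i\in C_c^\infty(\R^3)$,
independent of $s$, such that
$\|K_sf\|_*\le\eta\|f\|+\sum_i|\int f\psi_i\,dv|$.
\end{lemma}

\begin{proof}
Part (a) follows from $|v'|^2+|v_*'|^2=|v|^2+|v_*|^2$. By Carleman's
representation \cite{CIP}, $K_s$ has the kernel
\begin{equation}\label{ker}
k_s(v,w)=\frac{c_1T^{-3/2}}{|v-w|}\,e^{-(v\cdot e)^2/(2T)}
-2\pi\mu_s(v)|v-w|,\qquad e=\frac{v-w}{|v-w|},
\end{equation}
where $c_1>0$ and the first term is the kernel of $2Q^+(\mu_s,\cdot)$. Since
$|v|^2-|w|^2=(v\cdot e)^2-(w\cdot e)^2$ and $|v-w|=v\cdot e-w\cdot e$,
assumption \textbf{H3} gives
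\[
\beta(|v|^2-|w|^2)-\frac{(v\cdot e)^2}{2T}\le-c\big((v\cdot e)^2+|v-w|^2\big).
\]
Polar coordinates centered at $v$, and the bound
$\int_{\mathbb S^2}e^{-c(v\cdot e)^2}de\le C\jv^{-1}$, give (b) for the first
term. The second term contributes at most $C\jv\mu_s\|f\|$.

For (c), use (b) when $|v|>R$, with $R$ large. By \eqref{ker}, the map
$(s,v)\mapsto k_s(v,\cdot)$ is continuous into $L^1(e^{-\beta|w|^2}dw)$. The
image of $[0,1]\times\{|v|\le R\}$ is therefore covered by finitely many balls
of radius $\eta e^{-\beta R^2}$ with centers in $C_c^\infty$. These centers,
multiplied by $e^{\beta R^2}$, serve as $\psi_i$.
\end{proof}

The next estimate follows the iterated Duhamel argument of \cite{Vi,Guo}. The
wall is handled by a strict contraction of the wall-to-wall operator, as in
\cite{CZ}.

\begin{lemma}\label{L2}
Let $\Omega$ be $\Omega_\e$ with $\e$ small, or a cylinder $\R\times\omega$ with
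constant $p$ and $T$. Let $\theta_1,\theta_2\in[0,1]$, and let $g\in\D$ solve
\begin{equation}\label{th}
v\cdot\nabla_xg+p\nu_sg-\theta_1pK_sg+\theta_2v_1\mu_sN[g]=S,
\end{equation}
with incoming data $\theta_2\sigma[g]\mu_s+h$ on the wall and $h$ on the ends.
Then
\[
\|g\|\le C\big(\|S\|_*+\|h\|+V[g]\big),
\]
where, for some $\psi_i\in C_c^\infty(\R^3)$ independent of $\e$, $\theta_1$,
$\theta_2$, and $g$,
\[
V[g]=\sup_x\int_\Omega\frac{e^{-c|x-z|}}{|x-z|^2}H(z)\,dz,\qquad
H=|N[g]|+\sum_i\Big|\int g\psi_i\,dv\Big| .
\]
\end{lemma}

\begin{proof}
Put $U=v\cdot\nabla_xg+p\nu_sg$, and let $x_b=x-t_bv$ be the backward exit
point. As $p\nu_s\ge c\jv$, Duhamel's formula gives
\begin{equation}\label{duh}
|g(x,v)|\le e^{-c|x-x_b|}|g(x_b,v)|+\int_0^{t_b}e^{-c\jv t}|U(x-tv,v)|\,dt .
\end{equation}
By Lemma \ref{L1}(c), with $C$ independent of $\eta$,
\begin{equation}\label{U}
|U(x,v)|\le C\jv e^{-\beta|v|^2}\big(\|S\|_*+\eta\|g\|+H(x)\big).
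\end{equation}
Denote $I=\operatorname{ess\,sup}_x\int|g|\,dv$ and
$\Sigma=\operatorname{ess\,sup}|\sigma[g]|$. Since $H\le C_\eta I$, a first
small choice of $\eta$ yields
\begin{equation}\label{first}
\|g\|\le C\big(\|S\|_*+\|h\|+I+\Sigma\big).
\end{equation}

Now use \eqref{U} with a second value of $\eta$, which will define $V$. The
substitution $z=x-tv$ in polar coordinates shows that
\[
\int\jv^2e^{-\beta|v|^2}\int_0^{t_b}e^{-c\jv t}H(x-tv)\,dt\,dv\le CV[g].
\]
Put $Y=\|S\|_*+\|h\|+\eta\|g\|+V[g]$. Integrating \eqref{duh} in $v$ gives
$I\le C(\Sigma+Y)$. Integrating it against $(n\cdot v)_+$ at a wall point $x$
gives $|\sigma[g](x)|\le\vartheta(x)\Sigma+CY$, where
\[
\vartheta(x)=\frac{\int(n\cdot v)_+\,e^{-c|x-x_b|}\,\mu_{s(x_b)}
\mathbf 1_{\{x_b\text{ on the wall}\}}\,dv}{\int(n\cdot v)_+\,\mu_{s(x)}\,dv}.
\]
We have $|\mu_{s(x_b)}-\mu_{s(x)}|\le C\e|x-x_b|e^{-\beta|v|^2}$, so replacing
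$s(x_b)$ by $s(x)$ changes $\vartheta$ by at most $C\e$. The wall is $C^1$
uniformly in $\e$. Hence there is $d>0$ such that a backward ray, whose velocity
makes an angle less than $\pi/6$ with $n(x)$, does not meet the wall within
distance $d$. These velocities carry one quarter of the denominator, and thus
\[
\vartheta\le1-\tfrac14(1-e^{-cd})+C\e .
\]
For small $\e$ it follows that $\Sigma+I\le CY$. Insert this in \eqref{first}
and take $\eta$ small.
\end{proof}

Let $\e_k\to0$, let $g_k$ be bounded in $\D(\Omega_{\e_k})$, and let
$z_k\in[0,1/\e_k]$. Pass to a subsequence on which $\e_kz_k\to s$ and the
distance from $z_k$ to the ends either tends to infinity or stays bounded. In
the latter case, replace $z_k$ by the nearby end. Along a further subsequence
the functions $g_k(z_k+x_1,y,v)$, extended by zero, converge weakly-$*$ to a
function on $\mathbb I\times\omega_s\times\R^3$, where $\mathbb I$ is $\R$,
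$(0,\infty)$, or $(-\infty,0)$. Such a function is called a \emph{local limit}
at $s$.

\begin{lemma}\label{L3}
(a) If $v\cdot\nabla_xg_k+\Lambda g_k=S_k$, with diffuse reflection on the wall,
then a local limit solves the same problem with coefficients frozen at $s$. Its
source, its incoming data at $x_1=0$, and its flux are the weak limits of those
of the translates.

(b) If all local limits vanish, then $V[g_k]\to0$.

(c) The seminorm $V$ is compact on $\D(\Omega_\e)$ for fixed $\e$, and on the
functions in $\D(\R\times\omega)$ that do not depend on $x_1$.
\end{lemma}

\begin{proof}
(a) Parametrize the translated wall by
\[
(x_1,y)\mapsto\big(x_1,r(\e_kz_k+\e_kx_1)y\big),\qquad y\in\partial\omega .
\]
The normal and the surface element converge locally uniformly to those of the
cylinder. The traces are bounded, so they converge weakly-$*$ along a
subsequence. By Lemma \ref{L1}(a) and \eqref{ker}, the operator $L_s$ is norm
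continuous in $s$ and weakly-$*$ continuous in its argument. We may therefore
pass to the limit in Green's formula for compactly supported test functions.
This gives the equation, and identifies the limit of the traces with the trace
of the limit. The relation $(n\cdot v)_-(g_k-\sigma[g_k]\mu_s)=0$ and the
quantities $N[g_k]$, $\J[g_k]$ are linear in $g_k$ with locally uniformly
convergent coefficients, so they pass to the limit as well.

(b) Choose points $x^k$ at which the integral defining $V[g_k]$ is at least
$V[g_k]/2$, and take a local limit with $z_k=x^k_1$. By \textbf{F2}, the
translates of $\int g_k\psi_i\,dv$ and $\int g_k\,dv$ tend to zero in $L^1$ on
compact subsets of the limit cylinder. Since they are bounded, the translates of
$H$ tend to zero in $L^1$ on all bounded sets. As $H$ is bounded and
$e^{-c|z|}|z|^{-2}$ is integrable, $V[g_k]\to0$ along the subsequence. This
applies to every subsequence.

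(c) Apply the argument of (b) to $g_k-g$, where $g$ is a weak-$*$ limit of a
subsequence.
\end{proof}

\begin{lemma}\label{L4}
On each of the two spaces in Lemma \ref{L3}(c), the map $g\mapsto(S,h)$ defined
in Lemma \ref{L2} is a Fredholm operator of index zero into the corresponding
space of pairs with $\|S\|_*+\|h\|<\infty$.
\end{lemma}

\begin{proof}
For $\theta_1=\theta_2=0$ it is an isomorphism, by Duhamel's formula. The
estimate of Lemma \ref{L2} also bounds $\|v\cdot\nabla_xg\|_*$, by the equation.
Now use Lemma \ref{L3}(c) and \textbf{F3}.
\end{proof}

In the rest of this section $s$ is frozen, and $\mu=\mu_s$. The norm $\|\cdot\|$
may be much weaker than that of $L^2(\mu^{-1}dv)$. The gap is closed by a
splitting of $K$ of the type used in \cite{Ca,GMM}.

\begin{lemma}\label{L5}
Let $\beta<\beta'<1/(2T)$, and let $g\in\D$ solve $v\cdot\nabla_xg+pL_sg=S$ in a
cylinder or half-cylinder. If $S$ and the incoming trace have finite norms with
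exponent $\beta'$, then so has $g$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the inverse of $v\cdot\nabla_x+p\nu_s$ with zero incoming
data. By Lemma \ref{L1}(b), the operator
$E_R=\mathcal T\,p\mathbf 1_{|v|>R}K_s$ has norm at most $CR^{-2}<1$ for both
exponents, if $R$ is large. Now $g=E_Rg+g^\flat$, where $g^\flat$ is the
solution of the transport equation with source $S+p\mathbf 1_{|v|\le R}K_sg$ and
the incoming trace of $g$. The function $g^\flat$ has finite norm with exponent
$\beta'$, and hence so has $g=\sum_{j\ge0}E_R^jg^\flat$.
\end{proof}

\begin{lemma}\label{L6}
Let $\mathbb I$ be an interval, and let $f\in\D$ on $\mathbb I\times\omega_s$
satisfy $f=\Pi f$ and $v\cdot\nabla_xf=0$. If the trace of $f$ at almost every
wall point is a multiple of $\mu$, then $f$ is a constant multiple of $\mu$.
\end{lemma}

\begin{proof}
Write $f=(a_0+a\cdot v+a_4|v|^2)\mu$. Comparing powers of $v$ gives
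$\nabla a_0=\nabla a_4=0$ and $\nabla a+(\nabla a)^{\mathsf T}=0$. Thus $a_0$
and $a_4$ are constants, and $a$ is an infinitesimal rigid motion. On the wall
$a_4=0$ and $a=0$. A rigid motion that vanishes on a surface is zero.
\end{proof}

\begin{proposition}\label{Liou}
Let $\mathbb I$ be $\R$, $(0,\infty)$, or $(-\infty,0)$. Let $g\in\D$ solve
$v\cdot\nabla_xg+\Lambda g=0$ in $\mathbb I\times\omega_s$, with frozen
coefficients, diffuse reflection, and $\J[g]=0$. Assume that the incoming trace
at $x_1=0$ is $0$ if $\mathbb I=(0,\infty)$, and is $-\lambda\mu$, with
$\lambda\in\R$, if $\mathbb I=(-\infty,0)$. Then $g=0$, and $\lambda=0$ in the
last case.
\end{proposition}

\begin{proof}
Put $\lambda=0$ in the first two cases, and define
\[
\alpha(x_1)=\lambda+\int_0^{x_1}N[g]\,dx_1',\qquad f=g+\alpha\mu .
\]
Then $v\cdot\nabla_xf+pL_sf=0$, with diffuse reflection and $\J[f]=0$. If
$\mathbb I\ne\R$, the incoming trace of $f$ at $x_1=0$ vanishes. By Lemma
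\ref{L5}, $g$ has finite norm with some exponent $\beta'>1/(4T)$, so the
integrals below converge. Green's formula gives $E'=-W$, where
\begin{align*}
E(x_1)&=\int_{\omega_s}\!\int v_1\frac{f^2}{\mu}\,dv\,dy,\\
W(x_1)&=2p\int_{\omega_s}\!\int\frac{fL_sf}{\mu}\,dv\,dy
+\int_{\partial\omega_s}\!\int(n\cdot v)_+\frac{(f-\sigma[f]\mu)^2}{\mu}\ge0 .
\end{align*}
Because the flux vanishes, $E$ is unchanged when a multiple of $\mu$ is
subtracted from $f$ in a section. Hence $E=\iint v_1g^2/\mu$ is bounded, and $W$
is integrable on $\mathbb I$.

We claim that $E\to0$ at each infinite end. The functions
\[
f_k(x,v)=f(x_1+k,y,v)-\alpha(k)\mu,\qquad0<x_1<1,
\]
are bounded in $\D$ with exponent $\beta'$, since $\alpha$ is Lipschitz. As
$|k|\to\infty$, we have $\int_k^{k+1}W\to0$. So $f_k-\Pi f_k\to0$ in
$L^2(\mu^{-1})$ by \eqref{gap}, and $f_k-\sigma[f_k]\mu\to0$ on the wall. By
\textbf{F2}, a subsequence of $\Pi f_k$ converges strongly. The limit of $f_k$
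satisfies the assumptions of Lemma \ref{L6}, and so is a constant multiple of
$\mu$. Strong convergence and the uniform Gaussian bound give
$\int_k^{k+1}E\to0$ along the subsequence. Since $E$ is monotone, the claim
follows.

At a finite end, $E(0)\le0$ if $\mathbb I=(0,\infty)$, and $E(0)\ge0$ if
$\mathbb I=(-\infty,0)$. In all cases $\int_{\mathbb I}W\le0$, so $W=0$. By
Lemma \ref{L6}, $f=a_0\mu$ with $a_0$ constant, and $a_0=0$ if
$\mathbb I\ne\R$. Then $g=\gamma\mu$, where $\gamma=a_0-\alpha$ is bounded and
$\gamma'=-N[g]=-\gamma$. If $\mathbb I$ is unbounded below, boundedness forces
$\gamma=0$. If $\mathbb I=(0,\infty)$, then $\gamma(0)=0$, and again $\gamma=0$.
Finally, $\lambda=\alpha(0)=0$ when $\mathbb I=(-\infty,0)$.
\end{proof}

\section{Removal of the penalization}\label{S5}

The penalized equation is now coupled to the pressure. Call a family
$c_\e=c_\e(x,v)$ \emph{admissible} if:
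\begin{itemize}
\item $\|c_\e\|_*\le C$ and $\int c_\e\,dv=0$;
\item whenever $\e z_\e\to s\in(0,1)$, the translates $c_\e(z_\e+x_1,y,v)$
converge weakly-$*$ to a function $c(s)=c(s;y,v)$ that is odd in $v_1$;
\item $b(s):=-\J[A_s^{-1}c(s)]$ extends continuously to $[0,1]$.
\end{itemize}
Consider the following linear problem for $w=(g,q,\lambda)$, where $g\in\D$, $q$
is Lipschitz on $[0,1]$, and $\lambda\in\R$:
\begin{equation}\label{LP}
\left\{\begin{array}{l}
v\cdot\nabla_xg+\Lambda g+q(s)c_\e=S,\qquad q'(s)=N[g](s/\e),\\
g=\sigma[g]\mu_s\ \text{ on the wall, for }n\cdot v<0,\\
g=0\ \text{ for }x_1=0,\ v_1>0,\qquad
g=-\lambda\mu_1\ \text{ for }x_1=1/\e,\ v_1<0,\\
q(0)=d_0,\qquad q(1)=d_1+\e\lambda .
\end{array}\right.
\end{equation}
Denote $|w|=\|g\|+\sup|q|+|\lambda|$. If $\int S\,dv=0$, then $\J[g]$ is
constant, because no mass crosses the wall. Since $D>0$, the problem
\begin{equation}\label{lode}
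-Dq'+bq=j,\qquad q(0)=d_0,\quad q(1)=d_1,
\end{equation}
has a unique solution $(q,j)$ with $j$ constant, as an integrating factor shows.

\begin{proposition}\label{Plin}
Let $c_\e$ be admissible and $\e$ small. For all $d_0,d_1$, and all $S$ with
$\|S\|_*<\infty$ and $\int S\,dv=0$, problem \eqref{LP} has a unique solution,
and
\begin{equation}\label{est}
|w|\le C\big(\|S\|_*+|d_0|+|d_1|\big).
\end{equation}
If $S=0$ and $d_0,d_1$ are fixed, then, as $\e\to0$, the pair $(q,\J[g])$
converges uniformly to the solution of \eqref{lode}. In terms of that solution,
every local limit of $g$ at $s\in(0,1)$ equals
\begin{equation}\label{hat}
q'(s)\mu_s-A_s^{-1}\big(q'(s)v_1\mu_s+q(s)c(s)\big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: limits of bounded solutions.} Let $\e_k\to0$, and let $w_k$ be
solutions with $|w_k|\le C$, whose sources have zero mass and tend to zero, and
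whose data tend to $d_0,d_1$. The $q_k$ are uniformly Lipschitz. Along a
subsequence, $q_k\to q$ uniformly, $\J[g_k]\to j$, and $\lambda_k\to\lambda$,
with $q(0)=d_0$ and $q(1)=d_1$.

By Lemma \ref{L3}(a), a local limit $g$ at $s\in(0,1)$ solves
\[
v\cdot\nabla_xg+\Lambda g+q(s)c(s)=0,\qquad\J[g]=j,
\]
in $\R\times\omega_s$, with diffuse reflection. Put
\[
\kappa(s)=\frac{b(s)q(s)-j}{D(s)},\qquad
\hat g=\kappa\mu_s-A_s^{-1}\big(\kappa v_1\mu_s+q(s)c(s)\big).
\]
The second term of $\hat g$ is odd in $v_1$, so it is annihilated by $N$ and by
$\sigma$. Hence $N[\hat g]=\kappa$, and $\hat g$ solves the same problem as $g$,
with flux $-D\kappa+bq=j$. Proposition \ref{Liou} gives $g=\hat g$. As the local
limit is unique, for every $s\in(0,1)$
\[
\frac{q_k(s+\e_k)-q_k(s)}{\e_k}=\int_0^1N[g_k](s/\e_k+\xi)\,d\xi\to\kappa(s).
\]
Integration in $s$ and dominated convergence give $q'=\kappa$. Thus $(q,j)$
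solves \eqref{lode}, and $\hat g$ is the function \eqref{hat}.

\emph{Step 2: the estimate.} If \eqref{est} fails for arbitrarily small $\e$,
there is a sequence as in Step 1 with $|w_k|=1$ and $d_0=d_1=0$. Then $q=0$ and
$j=0$, so $\|S_k-q_kc_{\e_k}\|_*\to0$. Every local limit, now including those at
$s=0$ and $s=1$, satisfies the assumptions of Proposition \ref{Liou}, and hence
vanishes. The limit at the right end also gives $\lambda=0$. By Lemma
\ref{L3}(b) and Lemma \ref{L2}, $\|g_k\|\to0$. This contradicts $|w_k|=1$.

\emph{Step 3: solvability.} Fix a small $\e$ and substitute
$q(s)=d_0+\int_0^sN[g](s'/\e)\,ds'$. The map
$g\mapsto(q-d_0)c_\e$ is compact, by the Arzel\`a-Ascoli theorem. Apart from this
term, problem \eqref{LP} consists of the operator of Lemma \ref{L4} with
$\theta_1=\theta_2=1$, one more scalar unknown $\lambda$, and one more scalar
equation. Its index is therefore zero. It is injective by Step 2, and hence
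bijective.

The last assertions follow from \eqref{est}, Step 1, and uniqueness for
\eqref{lode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Step 1: reformulation.} Given $F\in\D$, define $q$, $g$, and $\lambda$ by
\begin{equation}\label{split}
\e q'=N[F]-q,\quad q(0)=p_0,\qquad F=q\mu_s+\e g,\qquad q(1)=p_1+\e\lambda .
\end{equation}
The first equation is equivalent to $q'=N[g]$. The Maxwellian $q\mu_s$ satisfies
the wall condition, and
\[
v\cdot\nabla_x(q\mu_s)=\e v_1\mu_sN[g]+\e qv_1\partial_s\mu_s .
\]
Hence $F$ solves problem \eqref{P} if and only if $w=(g,q,\lambda)$ solves
problem \eqref{LP} with
\begin{equation}\label{NL}
c_\e=c^0:=v_1\partial_s\mu_s,\quad(d_0,d_1)=(p_0,p_1),\quad
S=\e Q(g,g)-(q-p)L_sg .
\end{equation}
In this way the penalization is absorbed exactly by the gradient of $q\mu_s$.

\emph{Step 2: first approximation.} The family $c^0$ is admissible, with
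$b=b^0$. Let $w^0=(g^0,q^0,\lambda^0)$ solve problem \eqref{LP} with $c^0$, data
$(p_0,p_1)$, and $S=0$. By \eqref{Db}, the solution of \eqref{lode} is $(p,J)$.
Proposition \ref{Plin} gives
\[
|w^0|\le C,\qquad\zeta_\e:=\sup|q^0-p|\to0,\qquad\J[g^0]\to J,
\]
and the local limit of $g^0$ at $s\in(0,1)$ is the right hand side of
\eqref{prof}.

It follows that $c^1_\e=c^0+L_sg^0$ is admissible too. Indeed, $L_s\mu_s=0$, so
its local limits are independent of $x_1$ and odd in $v_1$. After scaling,
$b-b^0$ is a combination, with continuous coefficients, of the fluxes of the
solutions of \eqref{cell} with sources $L\varphi_1$ and $L\varphi_2$. These are
continuous in $\delta$ by Proposition \ref{Pcell}.

\emph{Step 3: existence.} Write $w=w^0+\tilde w$. Then \eqref{NL} holds if and
only if $\tilde w$ solves problem \eqref{LP} with $c^1_\e$, data $(0,0)$, and
source
\[
\mathcal R(\tilde w)=\e Q(g,g)-(q^0-p)L_sg-\tilde qL_s\tilde g,\qquad
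g=g^0+\tilde g .
\]
This source has zero mass. By Lemma \ref{L1}(a),
$\|\mathcal R(0)\|_*\le C(\e+\zeta_\e)$, and on the ball
$|\tilde w|\le\varrho\le1$ the Lipschitz constant of $\mathcal R$ is at most
$C(\e+\zeta_\e+\varrho)$. Fix $\varrho$ small, independently of $\e$. By
\eqref{est} and the contraction principle, for small $\e$ there is exactly one
solution in this ball, and $|\tilde w|\le C(\e+\zeta_\e)\to0$. Since
$\J[F]=\e\J[g]$, all the stated limits follow from Step 2.

\emph{Step 4: uniqueness.} Let $F\in\D$ solve problem \eqref{P} with
$\|F-p\mu_s\|\le\eta_0$, and decompose it by \eqref{split}. Then
\[
\e(q-p)'+(q-p)=N[F-p\mu_s]-\e p',\qquad(q-p)(0)=0,
\]
so $\sup|q-p|+\e\|g\|\le C(\eta_0+\e)$. Apply \eqref{est}, with the family
$c^0$, to $w-w^0$. By \eqref{NL},
\[
|w-w^0|\le C(\eta_0+\e)\|g\|\le C(\eta_0+\e)\big(1+|w-w^0|\big).
\]
For small $\eta_0$ and $\e$ this gives $|w-w^0|\le\varrho$, so $F$ is the
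solution of Step 3.

\emph{Step 5: nonnegativity.} Write $F=F_+-F_-$ with $F_\pm=\max(\pm F,0)$.
Since $\|g\|\le C$ and $q\ge c$, for small $\e$ we have $\nu[F]\ge c\jv$ and
$\sigma[F]=q+\e\sigma[g]>0$. Thus all incoming values of $F$ are positive.
Moreover, $F_-=0$ for $|v|\le R_\e$, where $R_\e\to\infty$ as $\e\to0$. Now
\[
v\cdot\nabla_xF+\nu[F]F\ge-2Q^+(F_+,F_-),\qquad F_+\le q\mu_s+\e|g| .
\]
Duhamel's formula for $|v|>R_\e$, with Lemma \ref{L1}(a) and (b), gives
$\|F_-\|\le C(R_\e^{-2}+\e)\|F_-\|$. Hence $F_-=0$ for small $\e$.
\end{proof}

\section{The flux law - thermal transpiration and Knudsen pumps}\label{S6}

This section uses Proposition \ref{Pcell} to study problem \eqref{law}, which
can be written as
\begin{equation}\label{ode}
p'=p\,\Gamma(\delta)\frac{T'}{T}-\frac{J\sqrt T}{r^3G_P(\delta)},\qquad
\delta=\frac{pr}{T}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{Pode}]
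The right hand side of \eqref{ode} is continuous, $C^1$ in $p>0$, strictly
decreasing in $J$, and bounded in modulus by $C(p+|J|)$. By comparison, among
positive solutions with $p(0)=p_0$, the value $p(1)$ is strictly decreasing in
$J$. This proves uniqueness and the assertion on the sign.

For $J\le0$ we have $p'\ge-Cp$, so the solution with $p(0)=p_0$ is positive on
all of $[0,1]$ and depends continuously on $J$. Suppose that $p(1)$ stayed
bounded as $J\to-\infty$. Then $p$ would stay in a compact subset of
$(0,\infty)$ on $[0,1]$, and \eqref{ode} would give $(e^{Cs}p)'\ge c|J|$, a
contradiction. Hence every $p_1\ge p_*$ is attained.

If $p_1<p_*$, solve backward from $p(1)=p_1$ with $J\ge0$. For $J=0$ we get
$p(0)<p_0$, and the same argument shows that $p(0)$ increases continuously to
infinity with $J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The first assertion follows from Theorem \ref{T1} and Proposition \ref{Pode}.
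Since $\Gamma$ is bounded, the solution of \eqref{zero} satisfies
$c\le p/p_0\le C$, with constants independent of $p_0$. Hence $\delta\to0$
uniformly in $s$ as $p_0\to0$, and $\delta\to\infty$ uniformly as
$p_0\to\infty$. Accordingly $\Gamma(\delta)$ tends uniformly to $1/2$ or to $0$.
Integrate \eqref{zero}.
\end{proof}

The construction below follows Knudsen's design \cite{Kn}: the temperature rises
along the narrow parts of the tube and falls along the wide parts.\medskip

\begin{proof}[Proof of Corollary \ref{C2}]
Choose an integer $k$ with $(T_+/T_-)^{k/4}>Z$. Divide $[0,1]$ into $k$ stages,
each consisting of four intervals. On the first, $r=r_-$ and $T$ increases from
$T_-$ to $T_+$. On the second, $T$ is constant and $r$ passes to $r_+$. On the
third, $r=r_+$ and $T$ decreases to $T_-$. On the fourth, $T$ is constant and
$r$ returns to $r_-$. All transitions are taken smooth.

The solution of \eqref{zero} satisfies
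\[
|\log(p/p_0)|\le2k\sup|\Gamma|\,\log(T_+/T_-),
\]
whatever the values of $r_\pm$. By Proposition \ref{Pcell}, we may thus choose
$r_-$ so small that $\Gamma\ge3/8$ on the heating intervals, and $r_+$ so large
that $|\Gamma|\le1/8$ on the cooling intervals. On the remaining intervals $p$
is constant. Hence $p_*\ge p_0(T_+/T_-)^{k/4}>Zp_0$, and Corollary \ref{C1}
applies.
\end{proof}

\section{Appendix}\label{S7}

This appendix contains the proof of Proposition \ref{Pcell}. Of the results
above it uses only Lemmas \ref{L1}-\ref{L6}, with $T=1$ and $p=\delta$. Double
integrals are over $\omega\times\R^3$.

\paragraph{Solvability}
By Lemma \ref{L4} with $\theta_1=1$ and $\theta_2=0$, problem \eqref{cell} has
index zero. Let $\varphi$ be a solution with $S=0$. By Lemma \ref{L5}, we may
multiply the equation by $\varphi/m$ and integrate. Together with \eqref{gap},
this shows that $\varphi=\Pi\varphi$ and that the outgoing trace vanishes. Lemma
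\ref{L6} and the boundary condition give $\varphi=0$. The operator is therefore
invertible. It is affine in $\delta$, so its inverse is analytic, and it
commutes with the reflection $v_1\mapsto-v_1$. By uniqueness, $\varphi_1$ and
$\varphi_2$ do not depend on the choice of $\beta\in(0,1/2)$.

\paragraph{Bounds for large $\delta$}
Denote $u^2=\iint(\varphi_1-\Pi\varphi_1)^2/m$. Multiplying the equation for
$\varphi_1$ by $\varphi_1/m$ gives $G_P\ge c\delta u^2$. Next, test it with
$\xi(y)v_1$, where $\xi\in C_c^\infty(\omega)$ and $\int\xi=1$. Since
$v_1\bv\,m$ is orthogonal to $\ker L$,
\[
1=-\iint v_1\,\bv\cdot\nabla\xi\,\varphi_1\le Cu .
\]
Hence $G_P\ge c\delta>0$.

The function $\varphi_1^*=\varphi_1(y,v_1,-\bv)$ solves
$-\bv\cdot\nabla_y\varphi_1^*+\delta L\varphi_1^*=v_1m$ and has zero outgoing
trace. Testing the equation for $\varphi_2$ with $\varphi_1^*/m$ gives the
reciprocity relation (cf.\ \cite{Lo})
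\[
-G_T=\iint v_1\chi\varphi_1^*=\iint v_1\chi\varphi_1 .
\]
Since $v_1\chi m$ is orthogonal to $\ker L$, we get $|G_T|\le Cu$. Therefore
\begin{equation}\label{large}
|\Gamma(\delta)|\le\frac{C}{\delta u}\le\frac{C}{\delta}.
\end{equation}

\paragraph{The limit $\delta\to0$}
Denote $[f]_\pm^2=\iint|\bv|^{\pm1}f^2/m$, and let $\mathcal T_\delta$ be the
inverse of $\bv\cdot\nabla_y+\delta\nu$ with zero incoming data. The backward
exit time satisfies $\tau(y,v)\le\operatorname{diam}\omega/|\bv|$. By
Minkowski's inequality in $L^2(\omega)$, for each fixed $v$, it follows that
\[
[\mathcal T_\delta S]_+\le\operatorname{diam}\omega\,[S]_- .
\]
By \eqref{ker}, the kernel of $m^{-1/2}Km^{1/2}$ is bounded in modulus by
$k^0(v-w)$, where $k^0(z)=C|z|^{-1}e^{-|z|^2/10}$. H\"older's inequality on unit
cubes, with exponents $7/3$ and $7/4$, gives
\[
\sup_v\int k^0(v-w)|\bar w|^{-1}dw<\infty .
\]
By Schur's test, $[Kf]_-\le C[f]_+$.

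The sources $S_1=v_1m$ and $S_2=v_1\chi m$ have finite norms $[\cdot]_-$, and
$[\varphi_i]_+<\infty$ because $\beta>1/4$ is allowed. The identity
$\varphi_i=\mathcal T_\delta S_i+\delta\mathcal T_\delta K\varphi_i$ then yields
$[\varphi_i-\mathcal T_\delta S_i]_+\le C\delta$ for small $\delta$. By dominated
convergence, $[\mathcal T_\delta S_i-\tau S_i]_+\to0$. Since
$|\iint v_1f|\le[S_1]_-[f]_+$, we conclude that
\[
G_P\to\iint v_1^2\tau m>0,\qquad G_T\to-\iint v_1^2\tau\chi m .
\]
The weight $v_1^2\tau$ is homogeneous of degree one in $v$. In spherical
coordinates, the mean of $|v|^2$ with respect to $v_1^2\tau m$ is therefore $4$,
and that of $\chi$ is $-1/2$. Hence $\Gamma\to1/2$. Together with
$G_P\ge c\delta$, \eqref{large}, and continuity in $\delta$, this completes the
proof of Proposition \ref{Pcell}.

\begin{thebibliography}{99}\small

\bibitem{AD} K. Aoki and P. Degond, Homogenization of a flow in a periodic
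channel of small section, Multiscale Model. Simul. 1 (2003).

\bibitem{ADTY} K. Aoki, P. Degond, S. Takata, and H. Yoshida, Diffusion models
for Knudsen compressors, Phys. Fluids 19 (2007).

\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of
homogenization, Comm. Pure Appl. Math. 40 (1987).

\bibitem{BP} R. Beals and V. Protopopescu, Abstract time-dependent transport
equations, J. Math. Anal. Appl. 121 (1987).

\bibitem{Be} N. Bernhoff, Linear half-space problems in kinetic theory: abstract
formulation and regime transitions, arXiv preprint (2022).

\bibitem{BG} N. Bernhoff and F. Golse, On the boundary layer equations with
phase transition in the kinetic theory of gases, Arch. Ration. Mech. Anal. 240
(2021).

\bibitem{Ca} R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann
equation, Comm. Pure Appl. Math. 33 (1980).

\bibitem{CIP} C. Cercignani, R. Illner, and M. Pulvirenti, The Mathematical
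Theory of Dilute Gases, Springer, 1994.

\bibitem{CZ} Z. Chang and M. Zhong, Non-isothermal plane Couette flow for the
Boltzmann equation in three dimensions, arXiv:2611.08159.

\bibitem{CCLS} C.-C. Chen, I.-K. Chen, T.-P. Liu, and Y. Sone, Thermal
transpiration for the linearized Boltzmann equation, Comm. Pure Appl. Math. 60
(2007).

\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim, and R. Marra, Non-isothermal
boundary in the Boltzmann theory and Fourier law, Comm. Math. Phys. 323 (2013).

\bibitem{EGMW} R. Esposito, Y. Guo, R. Marra, and L. Wu, Ghost effect from
Boltzmann theory, arXiv:2301.09427.

\bibitem{Go} F. Golse, Analysis of the boundary layer equation in the kinetic
theory of gases, Bull. Inst. Math. Acad. Sin. 3 (2008).

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, and R. Sentis, Regularity of
the moments of the solution of a transport equation, J. Funct. Anal. 76 (1988).

\bibitem{Gr} H. Grad, Asymptotic theory of the Boltzmann equation II, in
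Rarefied Gas Dynamics, Academic Press, 1963.

\bibitem{GMM} M. P. Gualdani, S. Mischler, and C. Mouhot, Factorization of
non-symmetric operators and exponential $H$-theorem, M\'em. Soc. Math. Fr. 153
(2017).

\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded
domains, Arch. Ration. Mech. Anal. 197 (2010).

\bibitem{Ic} A. Ichim, Rigorous derivation of the generalized Reynolds equation
from the Boltzmann equation, arXiv:2002.04093.

\bibitem{Ka} T. Kato, Perturbation Theory for Linear Operators, Springer, 1966.

\bibitem{Kn} M. Knudsen, Eine Revision der Gleichgewichtsbedingung der Gase.
Thermische Molekularstr\"omung, Ann. Phys. 31 (1910).

\bibitem{Lo} S. K. Loyalka, Kinetic theory of thermal transpiration and
mechanocaloric effect I, J. Chem. Phys. 55 (1971).

\bibitem{Ma} J. C. Maxwell, On stresses in rarified gases arising from
inequalities of temperature, Phil. Trans. R. Soc. 170 (1879).

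\bibitem{Re} O. Reynolds, On certain dimensional properties of matter in the
gaseous state, Phil. Trans. R. Soc. 170 (1879).

\bibitem{Sh} F. Sharipov, Rarefied gas flow through a long tube at arbitrary
pressure and temperature drops, J. Vac. Sci. Technol. A 15 (1997).

\bibitem{So} Y. Sone, Molecular Gas Dynamics, Birkh\"auser, 2007.

\bibitem{UYY} S. Ukai, T. Yang, and S.-H. Yu, Nonlinear boundary layers of the
Boltzmann equation: I. Existence, Comm. Math. Phys. 236 (2003).

\bibitem{Vi} I. Vidav, Spectra of perturbed semigroups with applications to
transport theory, J. Math. Anal. Appl. 30 (1970).

\bibitem{WC} K.-L. Wang and I.-K. Chen, On thermal transpiration and
thermomolecular pressure difference, arXiv:2602.21079.

\end{thebibliography}

\end{document}
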